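\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}
\newcommand{\Pav}{P_{\mathrm{av}}}
\newcommand{\Pfl}{P_{\mathrm{flow}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Typical dispersing billiards at all temperatures]{Thermodynamic formalism for typical dispersing billiards at all temperatures}
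\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit an open and dense set of finite horizon Sinai billiard tables on the two-torus in which almost every table has the following properties. For every real $t$, of either sign, the potential $-t\log J^uT$ has a unique equilibrium state, and this state mixes exponentially. The pressure $P(t)$ is finite, strictly convex and real analytic on the whole line, and so is the pressure of the billiard flow. Under the SRB measure, the finite-time Lyapunov exponent obeys a full large deviation principle. The corresponding averaged pressure equals $P(t)$ for $t>-1$ and jumps to $+\infty$ at $t=-1$, so the rate function ends in a half-line of slope $2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

\subsection{Set-up}
Fix $\Omega\ge1$ and $r\in\{3,4,\dots,\infty\}$. A Sinai billiard table is obtained by removing from $\bR^2/\bZ^2$ a family of $\Omega$ disjoint convex scatterers, whose boundaries are $C^r$ curves of positive curvature. We lift the table to the plane, and we call every lift a scatterer. All tables have \emph{finite horizon}: each straight line meets the interior of some scatterer.

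Write $e(\psi)=(\cos\psi,\sin\psi)$, and let $\perp$ denote rotation by $\pi/2$. We identify a table with the vector $Q=(Q_1,\dots,Q_\Omega)$ of support functions of its scatterers. On the $j$th scatterer, the point with outer normal $e(\psi)$ and the radius of curvature at this point are
\begin{equation}\label{eq:support}
q(\psi)=Q_j(\psi)e(\psi)+Q_j'(\psi)e(\psi)^\perp,\qquad R(\psi)=Q_j(\psi)+Q_j''(\psi)>0 .
\end{equation}
The tables then form an open subset $\cT^r$ of the vector space $C^r(\bR/2\pi\bZ)^\Omega$.

Let $T:M\to M$ be the collision map. A point of $M$ consists of a boundary point and the angle $\vf\in[-\pi/2,\pi/2]$ between the outgoing velocity and the normal. Let $\tau$ be the free flight time, and let $\musrb$ be the invariant probability measure with density proportional to $\cos\vf$. Let $M'\subset M$ be the set of \emph{regular} points, those whose trajectory is never tangent to a scatterer. The unstable Jacobian $J^uT$ is defined on $M'$. It is comparable to $1/\cos\vf\circ T$, so it is unbounded. We refer to \cite{CM} for the classical theory.

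\subsection{Pressure. Typical Tables. Theorems~\ref{thm:main} and~\ref{thm:ldp}. Corollary~\ref{cor:spectrum}}
For an invariant probability measure $\mu$ with $\mu(M')=1$, let $h_\mu$ be its entropy and let $\chi(\mu)=\int\log J^uT\,d\mu$ be its Lyapunov exponent. For $t\in\bR$ put
\begin{equation}\label{eq:P}
P(t)=\sup_\mu\bigl(h_\mu-t\chi(\mu)\bigr),\qquad
\Pfl(t)=\sup_\mu\frac{h_\mu-t\chi(\mu)}{\int\tau\,d\mu},
\end{equation}
where $\mu$ ranges over such measures with $\chi(\mu)<\infty$. By Abramov's formula, $\Pfl$ is the geometric pressure of the billiard flow. A measure attaining one of the suprema is an \emph{equilibrium state} for the map or for the flow.

Chen, Wang and Zhang \cite{CWZ} constructed equilibrium states for $t$ near $1$. Baladi and Demers \cite{BD2} proved that every table has a number $t_*>1$ such that, on $(0,t_*)$, the function $P$ is analytic and the equilibrium state is unique and exponentially mixing. Their paper is the starting point of this one. At $t=0$, the measure of maximal entropy was constructed in \cite{BD1} under a sparse recurrence condition, which Climenhaga and Day \cite{CD} removed. Polynomial bounds on its correlations were obtained in \cite{DK}. Bounded potentials and the flow are studied in \cite{Ca,BCD}.

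These works leave open what happens outside $[0,t_*)$, and the two sides present different obstacles. For large $t$, the pressure gap condition which defines $t_*$ may fail. For $t<0$, the potential is unbounded \emph{above}, so it rewards nearly grazing collisions. Climenhaga, Demers, Lima and Zhang \cite{CDLZ} showed that a periodic orbit with a single grazing collision forces $P(t)=+\infty$ for all $t<0$. A theory on the whole line must therefore exclude some tables. We use a local form of prevalence \cite{HSY}.

\begin{defin}\label{def:ae}
Let $U\subset\cT^r$ be open. A property holds for \emph{almost every table in $U$} if each point of $U$ has a neighbourhood $W$ and an integer $D$ such that the following is true. Let $\mathcal E$ be any finite-dimensional affine subspace whose direction contains all vectors of trigonometric polynomials of degree at most $D$. Then the property holds at Lebesgue almost every point of $\mathcal E\cap W$.
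\end{defin}

Our first main result places no restriction on $t$.

\begin{theorem}[Thermodynamic Formalism on the Whole Line]\label{thm:main}
There is an open and dense set $U\subset\cT^r$ such that the following hold for almost every table in $U$.
\begin{itemize}
\item[a)] Every $T$-invariant probability measure is carried by $M'$, and $\chi_{\max}:=\sup_\mu\chi(\mu)<\infty$.
\item[b)] The function $P$ is real analytic and strictly convex on $\bR$. For each $t\in\bR$ there is a unique equilibrium state $\mu_t$. It has exponential decay of correlations for H\"older observables, and $P'(t)=-\chi(\mu_t)$.
\item[c)] The function $\Pfl$ is real analytic and strictly convex on $\bR$, and the flow has a unique equilibrium state for each $t\in\bR$.
\end{itemize}
\end{theorem}

Put $\chi_{\min}=\inf_\mu\chi(\mu)$. Since entropies are bounded, $-P'$ maps $\bR$ bijectively onto $(\chi_{\min},\chi_{\max})$. We thus obtain the entropy spectrum on the whole interior of the range of exponents.

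\begin{cor}[Lyapunov Spectrum]\label{cor:spectrum}
For the tables of Theorem~\ref{thm:main} and each $\alpha\in(\chi_{\min},\chi_{\max})$, exactly one measure maximises entropy among the invariant measures with exponent $\alpha$. It is one of the $\mu_t$, and its entropy is $\min_t(P(t)+t\alpha)$.
\end{cor}

In the physics literature (see e.g.\ \cite{vBD}), pressure is defined by averaging over initial conditions:
\[
\Pav(t)=\lim_{n\to\infty}\frac1n\log\int (J^uT^n)^{1-t}\,d\musrb .
\]
For an area-preserving Anosov diffeomorphism the two definitions agree for all $t$. Our second main result determines exactly where they agree for billiards.

\begin{theorem}[Large Deviations. A Transition at $t=-1$]\label{thm:ldp}
For almost every table in $U$, the limit $\Pav(t)$ exists for all $t$, and
\[
\Pav(t)=P(t)\quad\text{for }t>-1,\qquad \Pav(t)=+\infty\quad\text{for }t\le-1 .
\]
Under $\musrb$, the variables $\frac1n\log J^uT^n$ satisfy the large deviation principle on $\bR$, with rate function $I(\alpha)=\sup_{t\ge-1}((1-t)\alpha-P(t))$. This function is infinite for $\alpha<\chi_{\min}$ and strictly convex on $[\chi_{\min},\chi(\mu_{-1})]$, and
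\[
I(\alpha)=2\alpha-P(-1)\qquad\text{for all }\alpha\ge\chi(\mu_{-1}).
\]
\end{theorem}

So the averaged pressure has a phase transition at a value of $t$ which does not depend on the table, while $P$ is analytic across that value. The proof shows that an exponent above $\chi(\mu_{-1})$ is produced at optimal cost by following $\mu_{-1}$ and then making one collision exponentially close to grazing. Large deviation principles near the mean, for bounded observables, go back to \cite{RY}.

We stress two limitations. First, ``almost every'' cannot be dropped: Proposition~\ref{prop:dense} implies that $P(t)=+\infty$ for all $t<0$ on a residual set of tables. Second, we do not know whether $U$ can be taken to have full measure in $\cT^r$, and the proof does not certify any particular table.

We prove Theorem~\ref{thm:main} in four steps.
\begin{itemize}
\item We show that almost every table in an open dense set is \emph{Diophantine}. Roughly, an orbit can come $e^{-m}$-close to a tangency only if its itinerary carries information of order $m$ before the expansion reaches $e^m$, in at least one time direction (Proposition~\ref{prop:dioph}).
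\item Near such a passage, the itinerary on one side almost determines the itinerary on the other. The information just found is therefore a loss of entropy. We deduce a pressure gap for all $t\ge0$, and for all $t<0$ such that $P(t)\ge A|t|$ (Proposition~\ref{prop:gap}). The constant $A$ is \emph{locally uniform in the table}.
\item We construct a one-to-one coding by a countable Markov shift, on which the gap becomes an exponential tail (Section~\ref{sec:markov}).
\item Tables having a regular periodic orbit with exponent larger than $A$ form an open dense set (Proposition~\ref{prop:dense}). For them, $P(t)\ge A|t|$ holds at every $t<0$ simultaneously.
\end{itemize}
The last step turns the mechanism of \cite{CDLZ} to our advantage. A periodic orbit close to grazing raises the pressure so much that the remaining deep passages, which take a long time to set up, cannot compete with it.

Several ideas are borrowed. Support functions were used as billiard coordinates by Bialy and Mironov \cite{BM}. Parameter exclusion and the division of orbits into bound and free stretches are modelled on \cite{BC}. Bounding the entropy of orbits which shadow singularities, in order to obtain a strongly positively recurrent coding, is in the spirit of \cite{Bu,BCS}. Our measure of information comes from universal coding; see \cite{Sh}.

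Section~\ref{sec:chains} describes orbits by a difference equation which remains regular at grazing. Section~\ref{sec:dioph} proves the Diophantine property, and Section~\ref{sec:count} proves the pressure gap. Sections~\ref{sec:markov} and~\ref{sec:dense} complete the proof of Theorem~\ref{thm:main}. Section~\ref{sec:ldp} proves Theorem~\ref{thm:ldp}.

\section{Orbits as Solutions of a Difference Equation}\label{sec:chains}

We work near a fixed table $Q^0$. Let $V\subset\cT^r$ be a small ball around $Q^0$ for the $C^3$ norm; it is fixed definitively in \S\ref{sec:transv}. Until Section~\ref{sec:count}, constants $C$ are uniform over $V$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

\subsection{Chains. The Shift Space $X$. Cells}\label{sec:X}
Choose $\tau_*\in(0,1)$ and $\tau_{\max}\ge1$ such that, for all tables in $V$, distinct scatterers are at distance at least $4\tau_*$, and segments which avoid the interiors of the scatterers have length at most $\tau_{\max}$. A \emph{letter} is an ordered pair of distinct scatterers, modulo $\bZ^2$, whose distance for $Q^0$ is at most $\tau_{\max}+1$. The set $\cA$ of letters is finite.

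A \emph{chain} consists of scatterers $O_k$, normal angles $\psi_k$ and direction angles $\theta_k$, for $k$ in an interval of $\bZ$, such that each $\omega_k=(O_k,O_{k+1})$ is a letter and the reflection law
\[
2\psi_k=\theta_{k-1}+\theta_k+\pi \pmod{2\pi}
\]
holds. Flight $k$ runs from collision $k$ to collision $k+1$. A chain with collisions $i,\dots,j$ includes the two \emph{boundary angles} $\theta_{i-1}$ and $\theta_j$. Put $n_k=e(\psi_k)$ and $v_k=e(\theta_k)$. Let $q_k\in\partial O_k$ be the point with normal $n_k$, and let $R_k$ be the radius of curvature there. Define
\[
c_k=n_k\cdot v_k=-n_k\cdot v_{k-1},\qquad \tau_k=(q_{k+1}-q_k)\cdot v_k,\qquad E_k=(q_{k+1}-q_k)\cdot v_k^\perp .
\]
A chain is an \emph{orbit} if $E_k=0$, $\tau_k>0$, $c_k\ge0$, and the segments $[q_k,q_{k+1}]$ avoid the interiors of all scatterers. An orbit is thus a billiard trajectory, in which each tangential contact may or may not be listed as a collision, and $c_k=\cos\vf_k$. When $c_k\ge0$ we set
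\[
u_k=\log(1/c_k)\in[0,\infty],\qquad \ell_k=1+u_k .
\]

Let $X=X(Q)$ be the compact space of bi-infinite orbits modulo $\bZ^2$, with the shift $\sigma$. Let $\pi:X\to M$ record collision $0$. It identifies the regular orbits with $M'$. Two chains are \emph{$\ve$-close at $k$} if their angles $\theta_{k-1},\psi_k,\theta_k$ differ by at most $\ve$.

\begin{lemma}\label{lem:unique}
An element of $X$ is determined by its letters. For each $\ve>0$ there are $N$ and a neighbourhood of $Q^0$ such that any two orbits, of any two tables in this neighbourhood, with the same letters on $[-N,N)$ are $\ve$-close at $0$.
\end{lemma}

\begin{proof}
For two bi-infinite orbits of one table with the same scatterers, put $F_k^-=(q_k'-q_k)\cdot(v'_{k-1}-v_{k-1})$ and $F_k^+=(q_k'-q_k)\cdot(v_k'-v_k)$. Since $v_k-v_{k-1}=2c_kn_k$, convexity gives
\begin{align*}
F_k^+-F_k^-&=2(c_k'n_k'-c_kn_k)\cdot(q_k'-q_k)\ge0,\\
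F_{k+1}^--F_k^+&=\tfrac12(\tau_k+\tau_k')|v_k'-v_k|^2\ge0 .
\end{align*}
This monotone sequence is bounded, so $v_k'-v_k\to0$ as $|k|\to\infty$. Hence it tends to $0$ at both ends and vanishes identically. Thus $v_k'=v_k$ for all $k$, and $q_k'=q_k$ whenever $c_k>0$. Such a $k$ exists by finite horizon, so the orbits coincide. The second claim follows by compactness.
\end{proof}

We shall apply the lemma with a small $\ve_0$ chosen in \S\ref{sec:transv}, and take $V$ inside the resulting neighbourhood. Consider all orbit segments, for all tables in $V$, with a given finite word of letters. Record the angles of the first and last $N+1$ collisions to within $\ve_0$. This sorts the segments into at most $C$ classes, defined by closed conditions, which we call \emph{cells}. Two segments in one cell are $\ve_0$-close at every collision.

\subsection{The Operator $H$. Shadowing and Screening}
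Vary $\theta_k$ by $\xi_k$, hence $\psi_k$ by $(\xi_{k-1}+\xi_k)/2$, and vary $Q$ by $\lambda g$. Since $dq/d\psi=Re^\perp$, the first variation of $E_k$ is $-(H\xi)_k+\lambda f_k(g)$, where
\begin{gather}
\label{eq:H}(H\xi)_k=\tau_k\xi_k+a_k(\xi_{k-1}+\xi_k)+a_{k+1}(\xi_k+\xi_{k+1}),\qquad a_k=R_kc_k/2,\\
\nonumber f_k(g)=(G_{k+1}-G_k)\cdot v_k^\perp,\qquad G_k=g(\psi_k)n_k+g'(\psi_k)n_k^\perp .
\end{gather}
Here $g(\psi_k)$ refers to the component of $g$ which belongs to $O_k$. The coupling $a_k$ vanishes at grazing, so a nearly grazing collision screens the past from the future.

The operator $H$ is symmetric. For a finite chain, $H^{-1}$ is taken with zero boundary values. Fix small $\gamma,\ve_1\in(0,1)$, and call a bounded positive sequence $w$ \emph{tempered} if $w_{k\pm1}\le e^\gamma w_k$. If $\tau_k\ge\tau_*$ and $c_k\ge-2\ve_1$, each diagonal entry of $H$ exceeds $e^\gamma(|a_k|+|a_{k+1}|)$ by at least $\tau_*/2$. Therefore, for tempered $w$,
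\begin{equation}\label{eq:inverse}
|y_k|\le w_k\ \text{ for all }k\quad\Longrightarrow\quad |(H^{-1}y)_k|\le Cw_k\ \text{ for all }k .
\end{equation}

\begin{lemma}[Shadowing]\label{lem:shadow}
Suppose that a chain satisfies $c_k\ge-\ve_1$, $\tau_k\ge2\tau_*$ and $|E_k|\le w_k$, where $w$ is tempered and $\sup w$ is small enough. Then one can change each $\theta_k$ by at most $Cw_k$, keeping the boundary angles if there are any, so that $E=0$. The solution is locally unique and $C^1$ in the boundary angles and the table. It is periodic if the chain is.
\end{lemma}

\begin{proof}
The $E_k$ are $C^2$ in the angles, with uniform bounds. By \eqref{eq:inverse}, the map $\xi\mapsto\xi+H^{-1}E(\theta+\xi)$ is a contraction of a ball for the norm $\sup_k|\xi_k|/w_k$, and also of a small ball for the supremum norm. The other claims follow from the implicit function theorem and uniqueness.
\end{proof}

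Next take two chains with the same scatterers and collisions $i,\dots,j$, for tables $Q$ and $Q+\lambda g$ in $V$. Assume that both have $c_k\ge0$ and $\tau_k\ge2\tau_*$, and that they are $\ve_1$-close everywhere. Put $\xi_k=\theta_k'-\theta_k$. Integrating the first variation along the straight path between them gives
\begin{equation}\label{eq:diff}
(\bar H\xi)_k=y_k:=\lambda\bar f_k(g)+E_k-E_k',\qquad i\le k<j,
\end{equation}
where bars denote averages along the path. We have $\bar\tau_k\ge\tau_*$. The angle $\theta_k-\psi_k$ moves linearly within $[-\pi/2,\pi/2]$, so $0\le\bar a_k\le C\max(c_k,c_k')$. Hence, if $\gamma$ is small enough,
\begin{equation}\label{eq:rho}
\rho_k:=\frac{\bar a_k}{\bar a_k+\tau_*}\le\exp\bigl(-\gamma\min(\ell_k,\ell_k')\bigr).
\end{equation}

\begin{lemma}[Screening]\label{lem:screen}
Every solution of $\bar H\xi=y$ satisfies, for $i\le k<j$,
\[
|\xi_k|\le\tau_*^{-1}\|y\|_\infty+|\xi_{i-1}|\prod_{l=i}^k\rho_l+|\xi_j|\prod_{l=k+1}^j\rho_l .
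\]
If $y=0$, then also $|\xi_k|\le e^{-\gamma}\max(|\xi_{i-1}|,|\xi_j|)$.
\end{lemma}

\begin{proof}
Let $(Lz)_k=(\bar\tau_k+\bar a_k+\bar a_{k+1})z_k-\bar a_kz_{k-1}-\bar a_{k+1}z_{k+1}$. This operator obeys the maximum principle, and $L|\xi|\le|y|$. The sequence $W_k=\prod_{l=k+1}^j\rho_l$ satisfies $W_{k-1}\le W_k$ and $\bar a_{k+1}W_{k+1}=(\bar a_{k+1}+\tau_*)W_k$, so $LW\ge0$. The other product is symmetric, and $L1\ge\tau_*$. This proves the first bound. The second follows from $L|\xi|\le0$, because $(\bar a_k+\bar a_{k+1})/(\bar\tau_k+\bar a_k+\bar a_{k+1})\le e^{-\gamma}$ for small $\gamma$.
\end{proof}

Together with Lemma~\ref{lem:unique}, this gives
\begin{equation}\label{eq:holder}
x,x'\in X\text{ have the same letters on }[-n,n)\ \Longrightarrow\ x,x'\text{ are }Ce^{-\gamma n}\text{-close at }0 .
\end{equation}
We call a function on $X$ \emph{H\"older} if its oscillation on these cylinders is exponentially small in $n$. We also need a bound in the expanding direction.

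\begin{lemma}\label{lem:step}
Suppose that $x,x'\in X$ have the same letter $\omega_0$, and that the oriented lines carrying their flights $0$ are at distance $d$. Then, for $k=0,1$,
\[
\dist(\pi\sigma^kx,\pi\sigma^kx')\le C\min\{d/c_k(x),\sqrt d\}.
\]
\end{lemma}

\begin{proof}
Consider the line with direction $\theta$ which enters (or leaves) a given scatterer at angle $\vf$. Its signed distance to the origin is Lipschitz in $\theta$, and has $\vf$-derivative $\pm R\cos\vf$. Hence $|\sin\vf-\sin\vf'|\le Cd$. The left side is at least $\frac12|\vf-\vf'|\cos\vf$ and at least $|\vf-\vf'|^2/C$.
\end{proof}

\subsection{The Expansion Factor $J$. The Clearance $\delta$}
Let $\beta_k$ be the radius of curvature of the unstable wave front just after collision $k$. The mirror formula \cite[Ch.~3]{CM} reads
\begin{equation}\label{eq:mirror}
\beta_k=\frac{a_k(\tau_{k-1}+\beta_{k-1})}{a_k+\tau_{k-1}+\beta_{k-1}} .
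\end{equation}
This recursion is a uniform contraction in $\beta_{k-1}\ge0$ and is Lipschitz in $(a_k,\tau_{k-1})$. So it defines a H\"older function $\beta_0$ on all of $X$. During flight $0$, the front is stretched by $J=1+\tau_0/\beta_0\ge1$. Since
\[
c_0J=c_0+\frac{2\tau_0}{R_0}+\frac{\tau_0c_0}{\tau_{-1}+\beta_{-1}},
\]
there is $C_0\ge1$ such that
\begin{equation}\label{eq:J}
\log J=u_0+\zeta,\qquad \zeta\text{ H\"older on }X,\qquad |\zeta|\le C_0 .
\end{equation}
The width of an unstable front is comparable to $c_0$ times its length in $M$. Hence, on $M'$,
\begin{equation}\label{eq:JuT}
J^uT^n\asymp Z_{[1,n]},\qquad\text{where}\quad Z_{[i,j]}=\prod_{k=i}^jJ\circ\sigma^k .
\end{equation}
In particular $\chi(\mu)=\int\log J\,d\mu$.

The \emph{clearance} $\delta(x)$ is the minimum of $c_0$ and of the distance from $[q_0,q_1]$ to the scatterers other than $O_0$ and $O_1$. It is a Lipschitz function of the angles at collisions $0$ and $1$. An orbit $x$ is regular if and only if $\delta(\sigma^kx)>0$ for all $k$.

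\section{Transversality and Diophantine Tables (Proposition~\ref{prop:dioph})}\label{sec:dioph}

\subsection{The Generic Condition (G)}
To move an orbit across a tangency, one would like to push the boundary at the point of tangency. The effect could be cancelled by other visits to the same point. We exclude this by a condition of the type studied in \cite{PS}:
\begin{itemize}
\item[(G)] No trajectory on the torus is tangent to the boundary at a point at which it also makes two transversal reflections.
\end{itemize}

\begin{lemma}\label{lem:G}
Condition (G) holds on a residual subset of $\cT^r$.
\end{lemma}

\begin{proof}
Suppose that (G) fails for $Q$ at a point $q$. Take the two transversal visits next to the tangential one, and reverse time if necessary. We obtain consecutive loops $\Gamma_1,\Gamma_2$ based at $q$, whose intermediate transversal reflections take place away from $q$. The tangency occurs either (i) between the loops, or (ii) at the start of $\Gamma_1$. Each loop has a transversal end, so it is not a straight segment.

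Ignore tangential contacts, and ignore obstruction of the flights. Each loop is then a chain whose end scatterers are replaced by points, that is, $a=0$ at both ends. Since $H$ is invertible, the loops persist when the base point $p$ moves in a small closed disc $\mathbb D\subset\bR^2$ around $q$ and the table moves in a small closed neighbourhood $\mathcal N$ of $Q$. Their initial and final direction angles $\alpha_i(p)$ and $\alpha_i^*(p)$ are $C^1$, and they do not depend on the boundary near $q$. Define
\[
\text{(i)}\quad F=\alpha_1^*-\alpha_2,\ \ \alpha=\alpha_2;\qquad\qquad\text{(ii)}\quad F=\alpha_1^*+\alpha_2-2\alpha_1,\ \ \alpha=\alpha_1,
\]
with $F$ taken modulo $2\pi$. Put $\Xi(p)=p-q(\alpha(p)\pm\pi/2)$, with the appropriate sign. Every nearby violation of (G) of the same type gives a point $p\in\mathbb D$ with $\Xi(p)=0$ and $F(p)=0$. Countably many such neighbourhoods cover all violations. It therefore suffices to show that the closed set of tables in $\mathcal N$ having such a $p$ has empty interior. We make three arbitrarily small perturbations.

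Translating the boundary arc near $q$ by a vector $z$ leaves $F$ unchanged and replaces $\Xi$ by $\Xi-z$. By Sard's theorem, we may thus assume that $\Xi$ has finitely many zeros $p_j$ in $\mathbb D$, all nondegenerate. They move continuously with the table, and no others appear.

Next we arrange that $F(p_j)\ne0$ or $dF(p_j)\ne0$ for every $j$. These conditions are open, so we treat one $j$ at a time. Suppose $F(p_j)=0$. We may vary the radii of curvature at the intermediate reflection points without moving these points or their normals. By \eqref{eq:H}, $dF(p_j)$ is a rational function of these radii, which is regular when they all vanish. It is enough to see that it is nonzero there. In that case the reflection points are pinned. Let $v,\tau$ be the direction and length of the last flight of $\Gamma_1$, and let $v',\tau'$ be those of the first flight of $\Gamma_2$. Then $d\alpha_1^*=v^\perp\cdot dp/\tau$ and $d\alpha_2=-v'^\perp\cdot dp/\tau'$. In case (i), $v=v'$, so $dF\neq0$. In case (ii), take $dp=e(\alpha_1)$. Then $d\alpha_1=0$ and $v'^\perp\cdot dp=-v^\perp\cdot dp\ne0$, so again $dF\ne0$.

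Now $\{F=0\}$ has zero area near each $p_j$, and so does its image under $\Xi$. A final translation by a small $z$ outside these images removes all common zeros.
\end{proof}

\subsection{Moving an Orbit Across a Tangency}\label{sec:transv}
From now on, $Q^0$ satisfies (G). For $z\in X(Q^0)$ with $c_0=0$, put
\[
y=H^{-1}(\mathbf 1_0-\mathbf 1_{-1}),\qquad D(z,g)=\sum_ky_kf_k(g),
\]
where $\mathbf 1_k$ is the unit vector at flight $k$. This is the first variation of the deflection $\theta_0-\theta_{-1}$ when the table moves in the direction $g$. By \eqref{eq:inverse}, $|y_k|\le Ce^{-\gamma|k|}$, and $D(z,g)$ is continuous in $z$.

\begin{lemma}\label{lem:nonzero}
For each such $z$ there is a vector $g$ of trigonometric polynomials with $D(z,g)>0$.
\end{lemma}

\begin{proof}
Let $k^-<0<k^+$ be the indices nearest to $0$ with $c_k=0$; they may be infinite. The operator $H$ decouples at $k^-$, $0$ and $k^+$, so $y_k=0$ unless $k^-\le k<k^+$. For $0\le k<k^+$, the numbers $Y_k=(-1)^ky_k$ are positive by the maximum principle. Summing their equations from $k$ onwards gives
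\[
a_k(Y_{k-1}-Y_k)=\sum_{l\ge k}\tau_lY_l>0,\qquad 0<k<k^+ .
\]
The past is symmetric. Thus $y_0>0>y_{-1}$, and on each side of $0$ the signs alternate and the moduli strictly decrease.

Put $s_k=n_k\cdot v_k^\perp=n_k\cdot v_{k-1}^\perp$. Summation by parts gives
\[
D(z,g)=\sum_ks_k(y_{k-1}-y_k)\,g(\psi_k)-\sum_kc_k(y_{k-1}+y_k)\,g'(\psi_k).
\]
Suppose that this vanishes for all trigonometric polynomials, hence for all $g\in C^1$. Test it on functions with bounded derivative, supported in a shrinking neighbourhood of a boundary point, with derivative $1$ at that point. We find that the total coefficient of $g'$ at each boundary point of the torus is zero. Then the total coefficient of $g$ at each point is zero too.

Consider the point $q_0$. By (G), it is visited transversally at most once. A visit at a time $k\in(k^-,k^+)\setminus\{0\}$ would contribute a nonzero coefficient of $g'$, which nothing could cancel. So only the times $k^-,0,k^+$ can contribute to the coefficient of $g$. Their contributions have moduli $|y_{k^-}|$, $|y_{-1}|+|y_0|$ and $|y_{k^+-1}|$. By strict monotonicity, cancellation forces $k^+=1$ and $q_1\in q_0+\bZ^2$. The line through $q_0$ and $q_1$ then avoids the interiors of all scatterers, contrary to finite horizon.
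\end{proof}

We treat nearly grazing collisions and near misses together. A \emph{marked chain of size at most $\ve$} is one of the following:
\begin{itemize}
\item an orbit with $c_0\le\ve$; in this case we put $d=0$;
\item the chain obtained from an orbit, one of whose flights passes at distance $d\le\ve$ from a third scatterer, by inserting this scatterer as collision $0$. The inserted normal points towards the flight, and $\theta_{-1}=\theta_0$ is the direction of the flight.
\end{itemize}
In both cases $0\le c_0\le\ve$, $|E_{-1}|=|E_0|=d$, and all other $E_k$ vanish. An orbit with $\delta(x)\le\ve$ yields a marked chain of size at most $\ve$. Its \emph{kind} records which case occurs, and which scatterer is inserted on which side. There are finitely many kinds.

\begin{proposition}[Transversality]\label{prop:transv}
There are $\ve_0\in(0,\ve_1)$, $c_*>0$, a finite set $\cG$ of vectors of trigonometric polynomials, and a ball $V$, with the following property. Let $x$ be a marked chain of size at most $\ve_0$ for $Q\in V$, and let $n^\pm\ge1$ satisfy $\sum_{k=1}^{n^\pm}\ell_{\pm k}\ge1/\ve_0$. Then there is $g\in\cG$ such that every marked chain $x'$ for a table $Q+\lambda g\in V$, which has the same scatterers as $x$ and is $\ve_0$-close to $x$ on $[-n^-,n^+]$, satisfies
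\[
\xi_0-\xi_{-1}=\bar D\lambda+O\Bigl(\prod_{k=1}^{n^-}\rho_{-k}+\prod_{k=1}^{n^+}\rho_k+d+d'\Bigr)
\]
for some $\bar D\ge c_*$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nonzero} and compactness, there are $\cG$ and $c_*$ with $\max_{g\in\cG}D(z,g)\ge2c_*$ for all $z$. Equation \eqref{eq:diff} and Lemma~\ref{lem:screen} give the stated formula with
\[
\bar D=\sum_k\bar y_k\bar f_k(g),\qquad \bar y=\bar H^{-1}(\mathbf 1_0-\mathbf 1_{-1}).
\]
Suppose that the lower bound on $\bar D$ fails along a sequence with $\ve_0\to0$ and $V$ shrinking to $Q^0$. Along a subsequence, $x$ converges to some $z\in X(Q^0)$ with $c_0=0$, and each of $n^\pm$ is constant or tends to infinity. Take $g$ with $D(z,g)\ge2c_*$, and chains $x'$ for which this $g$ gives $\bar D<c_*$. The averaged coefficients converge to those of $z$.

If $n^+$ is constant, then $c_k(z)=0$ for some $1\le k\le n^+$, because $\sum\ell_k\to\infty$. The vector $y$ of $z$ then vanishes from $k$ onwards. The same holds on the left. So $y$ solves the limiting boundary value problem in every case. By uniqueness and \eqref{eq:inverse}, $\bar y\to y$ in $\ell^1$. Hence $\bar D\to D(z,g)$, a contradiction.
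\end{proof}

We now fix $\ve_0$, and fix $V$ small enough that Lemma~\ref{lem:unique} applies with $\ve_0$.

\subsection{Profiles. The Information $\cI$. Diophantine Tables}
A sequence $(\ell_1,\dots,\ell_N)$ \emph{dominates} $(p_1,\dots,p_n)$ if $n\le N$ and $p_k\le\ell_k$ for $k\le n$.

\begin{lemma}[Profiles]\label{lem:profile}
For each $\ve>0$ there are an integer $K(\ve)$ and sets $\Pi(m)$, $m\ge1$, of at most $C_\ve e^{\ve m}$ finite sequences, each with sum at least $m$, such that every sequence in $[1,\infty]$ with sum at least $K(\ve)m$ dominates a member of $\Pi(m)$.
\end{lemma}

\begin{proof}
For an integer $K\ge2$, let $\Pi(m)$ consist of the sequences $p_k=1+(K-1)j_k$, with integers $j_k\ge0$, whose sum lies in $[m,m+K)$ and whose length is at most $m$. Rounding a finite $\ell_k$ down to such a value loses at most a factor $K$; an infinite $\ell_k$ is replaced by a large value. Stop when the rounded sum first reaches $m$, and lower the last $j_k$ as far as possible. This gives a dominated member of $\Pi(m)$. Since $\sum j_k\le j:=\lfloor(m+K)/(K-1)\rfloor$, we have $\#\Pi(m)\le m\binom{m+j}{j}$. Take $K$ large.
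\end{proof}

Let $\mathfrak m$ be a convex combination, with positive weights, of all stationary Markov measures on $\cA^\bZ$ of finite order with positive rational transition probabilities. Give weight $1/2$ to the uniform Bernoulli measure. The \emph{information} of a word is $\cI(w)=-\log\mathfrak m[w]$. It does not depend on the table, and it does not decrease when $w$ is extended on either side. Moreover
\begin{equation}\label{eq:kraft}
\sum_{|w|=n}e^{-\cI(w)}=1,\qquad \cI(w)\le|w|\log(2\#\cA).
\end{equation}

For $x\in X$, $i\in\bZ$ and $m\ge1$, let $n^\pm$ be the least positive integers with $\ell_{i\pm1}+\dots+\ell_{i\pm n^\pm}\ge m$. The intervals of letters $[i-n^-,i)$ and $[i,i+n^+)$ are the left and right \emph{blocks of level $m$ at $i$}. They have length at most $m$. We use the same name for the words which they carry.

\begin{proposition}[Diophantine Tables]\label{prop:dioph}
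There is $b\in(0,1)$, depending only on $Q^0$ and $V$, with the following property. Let $\mathcal E$ be a finite-dimensional affine space whose direction contains $\cG$. For almost every $Q\in\mathcal E\cap V$ there is $m_1$ such that:
\begin{itemize}
\item[(D)] if $x\in X(Q)$, $m\ge m_1$ and $\delta(x)\le e^{-m}$, then one of the two blocks of level $m$ at $0$ has information at least $bm$.
\end{itemize}
\end{proposition}

We call such tables \emph{Diophantine}.

\begin{proof}
Apply Lemma~\ref{lem:profile} with $\ve=\gamma/5$, and write $K_1=K(\gamma/5)$. A \emph{pattern of level $m$} consists of two profiles $p^\pm\in\Pi(m)$, two words $w^\pm$ of the corresponding lengths with $\cI(w^\pm)<\gamma m/5$, a kind, and a cell. By \eqref{eq:kraft}, there are at most $Ce^{4\gamma m/5}$ patterns.

Fix a pattern. Let $B$ be the set of tables in $V$ having an orbit in the given cell which has the letters $w^-$ and $w^+$ on the two sides of time $0$, whose sequences $(\ell_{\pm k})_{k\ge1}$ dominate $p^\pm$, and which yields at time $0$ a marked chain of the given kind and of size at most $e^{-m}$. The set $B$ is closed in $V$.

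Let $m$ be large and $Q\in B$. Take the direction $g$ which Proposition~\ref{prop:transv} assigns to such an orbit. If $Q+\lambda g\in B$, both deflections are $O(e^{-m})$, and both products of the $\rho_k$ are at most $e^{-\gamma m}$ by \eqref{eq:rho}. Hence $|\lambda|\le Ce^{-\gamma m}$. For each $g\in\cG$, the tables $Q\in B$ for which this implication holds form a Borel set. By Fubini's theorem, its measure in $\mathcal E$ is at most $C_{\mathcal E}e^{-\gamma m}$. By the Borel--Cantelli lemma, almost every table realises no pattern of large level.

For such a table, let $\delta(x)\le e^{-m}$ with $m$ large. The sequences $(\ell_{\pm1},\dots,\ell_{\pm n^\pm})$ dominate profiles of level $m'=\lfloor m/K_1\rfloor$. So one block contains a word of information at least $\gamma m'/5$. Take $b=\gamma/(10K_1)$.
\end{proof}

\section{Counting Lemmas. The Pressure Gap (Proposition~\ref{prop:gap})}\label{sec:count}

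Fix a Diophantine table in $V$. Constants $C$ and the threshold $m_1$ may now depend on this table. The constants $C_0$, $b$, $b'$, $K$ and $A$ do not. By \eqref{eq:kraft}, a block of information at least $bm$ has length at least $b'm$, where $b'=b/\log(2\#\cA)$.

\subsection{One Side Predicts the Other}
\begin{lemma}\label{lem:two}
No trajectory has three tangential contacts. All invariant probability measures on $X$ and on $M$ are carried by regular orbits. For each $N$ there is $d_N>0$ such that, if $S\subset X$ and $\pi S$ has diameter at most $d_N$, then the points of $S$ have at most four different words on $[-N,N)$.
\end{lemma}

\begin{proof}
If there were three tangential contacts, we could list all of them and put the middle one at time $0$. Then $\delta=0$, and the blocks of all levels have bounded length, contrary to (D). The second claim follows by Poincar\'e recurrence. Each fibre of $\pi$ has at most four points, and the last claim follows by compactness.
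\end{proof}

For $x\in X$ and $0\le i\le n$, put
\[
Y_i^-=\sum_{0\le k<i}\ell_k,\qquad Y_i^+=\sum_{i<k\le n}\ell_k .
\]
Let $K\ge1$ be the integer given by the next lemma. We say that $x$ has the \emph{event} $(i,m)$ in $[0,n]$ if
\[
\delta(\sigma^ix)\le e^{-Km}\qquad\text{and}\qquad Y_i^\pm\ge Km .
\]
Its blocks are the blocks of level $m$ at $i$. They lie in $[0,n)$.

\begin{lemma}[Prediction]\label{lem:predict}
There is $K$, depending only on $Q^0$ and $V$, such that the following holds for all large $m$ and all $i,n$. Among the orbits which have the event $(i,m)$ and given letters on $[0,i)$, at most $e^{bm/8}$ different right blocks occur. The same holds for left blocks, given the letters on $[i,n)$.
\end{lemma}

\begin{proof}
We treat right blocks; the other case is symmetric. Let $\Gamma$ be a large integer, and put $K=\Gamma K(b/(32\Gamma))$. The sequence $(\ell_{i-1},\dots,\ell_0)$ dominates one of at most $Ce^{bm/32}$ profiles of level $\Gamma m$. Sort the orbits by this profile, by kind, and by the cell of the corresponding segment.

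Compare the marked chains of two orbits in one class, from the far end of the profile up to the marked collision. By Lemma~\ref{lem:screen} and \eqref{eq:rho}, their directions just before the marked collision differ by $O(e^{-\gamma\Gamma m})$. Both incoming lines are tangent to the marked scatterer, on the same side, up to $O(e^{-Km})$, and both deflections are $O(e^{-Km})$. So the lines carrying flight $i$ of the two orbits are $O(e^{-\gamma\Gamma m})$-close. By Lemma~\ref{lem:step}, the orbits are $O(e^{-\gamma\Gamma m/2})$-close at $i$.

Suppose that the two orbits also share the letters on $[i,i+j)$, where $j$ is less than the length of their right blocks. Then $\ell_{i+1}+\dots+\ell_{i+j}<m$. By Lemma~\ref{lem:step}, their distance has grown by time $i+j$ by a factor at most $C_1^m$, with $C_1$ uniform over $V$. Choose $\Gamma$ with $\gamma\Gamma/2\ge1+\log C_1$. The distance at time $i+j$ is then $O(e^{-m})$.

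Choose $N$ with $\log4\le bN/32$, and apply Lemma~\ref{lem:two} at $j=0,N,2N,\dots$. For large $m$, each class has at most $m4^{m/N+1}$ right blocks. The total is at most $Cme^{bm/16}$.
\end{proof}

Enlarge $m_1$ so that the lemma holds for $m\ge m_1$.

\subsection{The Total Level $\Lambda_n$. Boundedness of Lyapunov Exponents}
An event $(i,m)$ is of \emph{right type} if its right block has information at least $bm$. \emph{Left type} is defined in the same way. By (D), every event with $m\ge m_1$ has at least one type. A \emph{packing} is a family of events of right type with disjoint right blocks, or a family of events of left type with disjoint left blocks. For $m_0\ge m_1$, let $\Lambda_n^{m_0}(x)$ be the largest sum of levels of a packing in $[0,n]$ whose levels are all at least $m_0$. Then
\begin{equation}\label{eq:Lambda}
0\le\Lambda_n^{m_0}\le n/b',
\end{equation}
and $\Lambda_n^{m_0}$ is nonincreasing in $m_0$. Define the truncated depths
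\[
\tilde u_i=\min(u_i,Y_i^-,Y_i^+),\qquad 0\le i\le n .
\]
They are finite by Lemma~\ref{lem:two}.

\begin{lemma}\label{lem:excess}
For $m_0\ge m_1$, we have $\sum_i\tilde u_i\mathbf 1_{\{\tilde u_i\ge Km_0\}}\le8K\Lambda_n^{m_0}$. Consequently $\sum_i\tilde u_i\le Cn$ and $\chi_{\max}<\infty$.
\end{lemma}

\begin{proof}
Each index in the sum gives an event $(i,m_i)$ with $m_i=\lfloor\tilde u_i/K\rfloor\ge\tilde u_i/(2K)$. Among those of right type, select the leftmost, say $i$, and discard the others in its right block $[i,i+n^+)$. The discarded levels sum to at most $\ell_{i+1}+\dots+\ell_{i+n^+-1}<m_i$. Repeat with the remaining indices. The selected events form a packing, so the levels of right type sum to at most $2\Lambda_n^{m_0}$. Left type is symmetric. This proves the first bound, and \eqref{eq:Lambda} gives the second.

Since $Y_i^-\ge i$ and $Y_i^+\ge n-i$, we have $\tilde u_i\ge\min(u_i,L)$ for $L\le i\le n-L$. Integrating and letting $n\to\infty$ gives $\int\min(u_0,L)\,d\mu\le C$ for all $L$ and all invariant $\mu$. Now use \eqref{eq:J}.
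\end{proof}

Lemmas~\ref{lem:two} and~\ref{lem:excess} prove Theorem~\ref{thm:main}(a) for Diophantine tables. In particular, both pressures are finite and continuous on $\bR$.

\subsection{The Main Estimate}
We treat the map and the flow together. Let $\varrho=1$ for the map and $\varrho=\tau$ for the flow, so that $\varrho\ge\tau_*$. Until the end of Section~\ref{sec:markov}, $P$ denotes the corresponding pressure. Put
\begin{equation}\label{eq:A}
A=\frac{40\,C_0K}{\tau_*b'},
\end{equation}
and assume that
\begin{equation}\label{eq:large}
P(t)\ge A|t|\qquad\text{for all }t<0 .
\end{equation}
Fix $t\in\bR$, and let $t^-=\max(-t,0)$. The potential $\phi=-t\log J-P(t)\varrho$ satisfies $\sup_\mu(h_\mu+\int\phi\,d\mu)=0$. Write $S_n$ for Birkhoff sums. For $t<0$ define
\begin{gather*}
\phi^L=|t|\bigl(\zeta+\min(u_0,L)\bigr)-P(t)\varrho,\\
\Phi_n=\sum_{i=0}^{n-1}\Bigl(|t|(\zeta\circ\sigma^i+\tilde u_i)-P(t)\varrho\circ\sigma^i\Bigr).
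\end{gather*}
For $t\ge0$ put $\phi^L=\phi$ and $\Phi_n=S_n\phi$. In all cases $\phi^L$ is upper semicontinuous, and $\phi^L\le\phi$.

\begin{lemma}\label{lem:info}
For all $L$ and $\eta>0$ there is $C_{L,\eta}\ge0$ such that
\[
S_n\phi^L(x)+\cI(\omega_0\cdots\omega_{n-1})\le\eta n+C_{L,\eta}\qquad\text{for all }x\in X,\ n\ge1 .
\]
\end{lemma}

\begin{proof}
Otherwise the left side exceeds $\eta n$ along a sequence of points with $n\to\infty$. Their empirical measures accumulate on an invariant measure $\mu$. Along a subsequence, $\limsup S_n\phi^L/n\le\int\phi\,d\mu$. Also, $\limsup\cI/n$ is at most the cross-entropy of $\mu$ with respect to each Markov measure occurring in $\mathfrak m$. The infimum of these cross-entropies is $h_\mu$. So $h_\mu+\int\phi\,d\mu\ge\eta$, which is impossible.
\end{proof}

\begin{proposition}[Pressure Gap]\label{prop:gap}
Let $\kappa=b/8+8C_0Kt^-$. For each $\eta>0$ there are $m_0$ and $C$ such that
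\[
\sum_{|w|=n}\ \sup_{x\in[w]}\exp\bigl(\Phi_n(x)+\kappa\Lambda_n^{m_0}(x)\bigr)\le Ce^{\eta n}\qquad\text{for all }n\ge1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed truncation.} Put $\kappa'=\kappa+8Kt^-$. We claim that for every $L$ there is $m(L)\ge\max(L,m_1)$ such that
\begin{equation}\label{eq:step1}
\sum_{|w|=n}\ \sup_{[w]}\exp\bigl(S_n\phi^L+\kappa'\Lambda_n^{m(L)}\bigr)\le Ce^{2\eta n}.
\end{equation}
Consider a block of a packing, of level $m\ge L$ and length $l\ge b'm$. Let $S$ be the sum of $\phi^L$ over it. Lemma~\ref{lem:info} gives $S\le\eta l+C_{L,\eta}-bm$. If $t<0$, there is a second bound. Apart from the first time of the block, the $\ell_k$ in the block sum to less than $m$. So \eqref{eq:J}, \eqref{eq:A} and \eqref{eq:large} give
\[
S\le3C_0|t|m-A|t|\tau_*b'm\le-2(8C_0K+8K)|t|m .
\]
Averaging the two bounds when $t<0$, we obtain for every $t$
\begin{equation}\label{eq:block}
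S+\kappa'm\le\eta l+C_{L,\eta}-3bm/8 .
\end{equation}

The \emph{shape} of a packing consists of its type, the positions of its blocks, and their levels. There are at most $n/(b'm(L))$ blocks, and the levels sum to at most $n/b'$. So there are at most $Ce^{\eta n}$ shapes if $m(L)$ is large. Fix a shape, say of right type, and sum over the words compatible with it, choosing the letters from left to right. A gap of length $l$ between blocks contributes at most $\exp(\eta l+C_{L,\eta})$, by Lemma~\ref{lem:info} and \eqref{eq:kraft}. Given the preceding letters, a block can be chosen in at most $e^{bm/8}$ ways, by Lemma~\ref{lem:predict}, and \eqref{eq:block} bounds each choice. If $bm(L)\ge8C_{L,\eta}$, the product of all these factors is at most $\exp(\eta n+C_{L,\eta})$. Shapes of left type are summed from right to left. This proves \eqref{eq:step1}.

\emph{Step 2: removing the truncation.} For $t\ge0$ there is nothing left to do. Let $t<0$. Depths between $L$ and $Km(L)$ are controlled neither by $\phi^L$ nor by $\Lambda_n^{m(L)}$, so we let $L$ depend on $x$. Put $L_1=1$ and $L_{j+1}=Km(L_j)$, taking the numbers $m(L_j)$ increasing. By Lemma~\ref{lem:excess}, $\sum_i\tilde u_i\le Cn$. Hence there is $N$, independent of $x$ and $n$, such that for each $x$ some $j\le N$ satisfies
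\[
|t|\sum_i\tilde u_i\mathbf 1_{\{L_j\le\tilde u_i<L_{j+1}\}}\le\eta n .
\]
If $\tilde u_i<L_j$, then $\tilde u_i\le\min(u_i,L_j)$. So, for this $j$, Lemma~\ref{lem:excess} gives
\[
\Phi_n\le S_n\phi^{L_j}+\eta n+8K|t|\Lambda_n^{m(L_j)} .
\]
Take $m_0=m(L_N)$, so that $\Lambda_n^{m_0}\le\Lambda_n^{m(L_j)}$. Summing \eqref{eq:step1} over $j\le N$ gives the bound $Ce^{3\eta n}$, and $\eta$ was arbitrary.
\end{proof}

\section{A Markov Coding. Equilibrium States and Analyticity}\label{sec:markov}

\subsection{Free Times. The Graph}
This subsection applies to every table in $V$. Put $\vartheta=e^{-\gamma/2}$. A word indexed by $[-k,k)$ is \emph{safe} if its cylinder in $X$ is nonempty and $\delta\ge\vartheta^k$ on it. Let $r(x)$ be the least $k\ge1$ for which the word of $x$ on $[-k,k)$ is safe; all its longer central words are then safe. By \eqref{eq:holder},
\begin{equation}\label{eq:radius}
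\vartheta^{r(x)}\le\delta(x)\le C\vartheta^{r(x)} .
\end{equation}
In particular, $r(x)<\infty$ if and only if $\delta(x)>0$.

Fix a large integer $r_0$. Say that $x$ is \emph{free at time $j$} if
\[
r(\sigma^ix)\le r_0+|i-j|\qquad\text{for all }i\in\bZ .
\]
Define a graph as follows. Its vertices are the words on $[-r_0,r_0)$ of points which are free at $0$; there are finitely many. An \emph{edge of length $n$} is the word on $[-r_0,n+r_0)$ of a point which is free at $0$ and at $n$, and at no time in between. It leads from its first $2r_0$ letters to its last $2r_0$ letters.

\begin{lemma}\label{lem:coding}
If $r_0$ is large, concatenation is a bijection from bi-infinite paths onto the set of points which are free at $0$ and at infinitely many positive and negative times. It conjugates the shift on paths to the first return to a free time. If two paths agree on the edges $-k,\dots,k$, with $k\ge0$, then the sums of $\log J$ and of $\varrho$ over edge $0$ differ by at most $C\upsilon^k$, for a fixed $\upsilon<1$.
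\end{lemma}

\begin{proof}
A path gives a sequence of letters with marked times. Let $\bar r_i$ be $r_0$ plus the distance from $i$ to the marked times. The word on $[i-\bar r_i,i+\bar r_i)$ lies within one edge and is safe. Choose an orbit $y^i$ in its cylinder. By \eqref{eq:holder}, $\sigma y^i$ and $y^{i+1}$ are $O(e^{-\gamma\bar r_i})$-close near time $0$. So the angles $\theta_i=\theta_0(y^i)$, with normals near $\psi_0(y^i)$, define a chain with $E_i=O(e^{-\gamma\bar r_i})$. Lemma~\ref{lem:shadow} corrects it by $O(e^{-\gamma\bar r_i})$. This is much less than $\vartheta^{\bar r_i}\le\delta(y^i)$, so the result is a regular orbit $x$.

It satisfies $r(\sigma^ix)\le\bar r_i$, so it is free at the marked times, and $r(\sigma^ix)$ is determined by the edge containing $i$. For a point which is free at $0$ and $n$, only an index $i\in(0,n)$ can violate freeness at a time in $(0,n)$. Hence $x$ is not free at any unmarked time. Injectivity follows from Lemma~\ref{lem:unique}.

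Finally, if two paths agree on the edges $-k,\dots,k$, then at a time $i$ of edge $0$ the values of $u_i$ differ by $O(e^{-\gamma(\bar r_i+k)}\vartheta^{-\bar r_i})$. These bounds sum to $O(e^{-\gamma k})$. The functions $\zeta$ and $\varrho$ are H\"older.
\end{proof}

\begin{cor}\label{cor:periodic}
For every table in $V$, regular periodic points are dense in $M$.
\end{cor}

\begin{proof}
We have $\musrb(\delta<\ve)\le C\ve$. By the Borel--Cantelli lemma and \eqref{eq:radius}, almost every point is free at $0$ for all large $r_0$. Almost every free point returns to its vertex at a later free time. Repeating this closed path gives a regular periodic point within $Ce^{-\gamma r_0}$ of it.
\end{proof}

\subsection{Exponential Tails}
Return to a Diophantine table satisfying \eqref{eq:large}, and fix $t$. An ergodic measure which charges the free points \emph{lifts}: by Lemma~\ref{lem:coding}, it induces an invariant measure on the paths of one strongly connected component of the graph. Let $\mathbf n$ be the length of edge $0$, and let $F$ be the sum of $\phi$ over this edge.

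\begin{proposition}\label{prop:tail}
There is $\eta>0$ such that, for all large $r_0$:
\begin{itemize}
\item[a)] the sum of $\sup e^F$ over the edges of length $n$ is at most $Ce^{-\eta n}$, and the sum of $\log J$ over such an edge is at most $Cn$;
\item[b)] every ergodic measure with $h_\mu+\int\phi\,d\mu>-\eta$ lifts.
\end{itemize}
\end{proposition}

\begin{proof}
Write $r_i=r(\sigma^ix)$, and call $[i-r_i,i+r_i]$ a \emph{window} if $r_0<r_i<\infty$. Suppose that a window lies in $[0,n]$. By \eqref{eq:radius}, $(i,\lfloor\gamma r_i/(4K)\rfloor)$ is an event. Its blocks lie in the window, and its level exceeds any given $m_0$ if $r_0$ is large. From any family of windows we can extract a disjoint subfamily covering a third of the union. We then keep the events of the type with the larger total level. Thus
\begin{equation}\label{eq:cover}
\Lambda_n^{m_0}(x)\ge b_1\,\#\{\text{times covered by windows contained in }[0,n]\},
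\end{equation}
where $b_1>0$ depends only on $\gamma$ and $K$. Put $\eta=bb_1/32$, so that $\kappa b_1\ge4\eta$. Take $m_0$ from Proposition~\ref{prop:gap}, and then take $r_0$ large.

a) Let $x$ begin with an edge of length $n$. We consider the orbit segment from time $-r_0$ to time $n+r_0$. Every time in $(0,n)$ is covered by a window contained in this segment. For $0\le i\le n$, \eqref{eq:radius} gives $u_i\le r_0+\min(i,n-i)$, so these depths are not truncated. At the other times $\delta\ge\vartheta^{2r_0}$. Hence
\[
\bigl(\Phi_{n+2r_0}+\kappa\Lambda^{m_0}_{n+2r_0}\bigr)(\sigma^{-r_0}x)\ge F(x)+4\eta n-C .
\]
The first claim now follows from Proposition~\ref{prop:gap}, and the second from Lemma~\ref{lem:excess}.

b) Suppose that $\mu$ gives no mass to the free points. Almost every orbit is regular, so time $0$ is almost surely covered by a window. Choose $r'$ such that it is covered by a window of radius at most $r'$ with probability greater than $1/2$. By the ergodic theorem and \eqref{eq:cover}, $\liminf\kappa\Lambda_n^{m_0}/n\ge2\eta$ almost surely. Also $\Phi_n\ge S_n\phi^L-2t^-L^2$ for every integer $L$, so $\liminf\Phi_n/n\ge\int\phi\,d\mu$. By the Shannon--McMillan--Breiman theorem, a set of measure $1/2$ meets at least $e^{n(h_\mu-o(1))}$ cylinders of length $n$. Proposition~\ref{prop:gap} therefore gives $h_\mu+\int\phi\,d\mu+2\eta\le\eta$.
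\end{proof}

\subsection{Existence, Uniqueness, Mixing and Analyticity}
We use three known results.

\smallskip\noindent
(R1) \emph{Connecting orbits.} If $p,p'$ are regular periodic points of a finite horizon Sinai billiard, then for all large $n$ the set $T^nW^u_{\rm loc}(p)$ meets $W^s_{\rm loc}(p')$ at a point of $M'$. This is the standard consequence of the mixing of $\musrb$ and of \cite[Lemmas~7.87 and~7.90]{CM}; see \cite[\S3.5]{BD2} and \cite[\S5]{LOP}.

\smallskip\noindent
(R2) \emph{Gibbs measures} (\cite[Ch.~2]{MU}, \cite{Sa}). Consider the one-sided paths of a strongly connected graph with finitely many vertices and countably many edges. Let $f$ have oscillation $O(\upsilon^k)$ on cylinders of $k\ge1$ edges, with $\upsilon<1$, and assume $\sum_{\rm edges}\sup(1+|f|)e^f<\infty$. Then $\cP(f)=\sup\{h_\nu+\int f\,d\nu:\int f\,d\nu>-\infty\}$ is finite. It is attained at a unique measure, which is an ergodic Gibbs measure. If the graph is aperiodic, $e^{\cP(f)}$ is a simple isolated eigenvalue of the transfer operator on bounded H\"older functions, and the rest of the spectrum lies in a smaller disc.

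\smallskip\noindent
(R3) \emph{Towers} (\cite[Theorem~3]{Y2}, with the reduction to the one-sided case in \cite[\S4]{Y1}). Consider a tower over a countable full shift with a Gibbs measure as in (R2). If the return time has an exponential tail and its values have greatest common divisor $1$, then correlations decay exponentially for bounded observables whose dependence on the distant past and future is exponentially small in the elapsed time.

\smallskip
By Lemma~\ref{lem:coding} and Sinai's lemma, the sums of $\log J$ and $\varrho$ over edge $0$ are cohomologous, through bounded functions, to functions of the future with the regularity required in (R2). We use this without further comment.

\begin{proposition}\label{prop:conclusion}
For a Diophantine table satisfying \eqref{eq:large}, part (b) of Theorem~\ref{thm:main} holds if $\varrho=1$, and part (c) holds if $\varrho=\tau$.
\end{proposition}

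\begin{proof}
\emph{Existence.} Fix $t$ and a large $r_0$. By Proposition~\ref{prop:tail}(a), (R2) applies on each component to $F+\ve\mathbf n$ for small $|\ve|$. The Gibbs measure of $F$ has $\int\mathbf n<\infty$, so it comes from an invariant measure on $X$. Abramov's formula gives $\cP(F)\le0$. Call a component \emph{dominant} if the supremum of $h_\mu+\int\phi\,d\mu$, over the measures which lift to it, is $0$. There are finitely many components, so one is dominant by Proposition~\ref{prop:tail}(b). On a dominant component, $\cP(F+\ve\mathbf n)\ge0$ for all $\ve>0$. This convex function of $\ve$ is finite near $0$, so $\cP(F)=0$. Thus each dominant component carries exactly one equilibrium state. Every ergodic equilibrium state arises in this way.

\emph{Uniqueness.} Let $\mu,\mu'$ come from dominant components, and let $p,p'$ be periodic points coded by these components. Replace $r_0$ by a larger $r_0'$; free points remain free. Since Gibbs measures have full support, $\mu$-typical paths contain arbitrarily many consecutive repetitions of the cycle of $p$. So, in the new graph, $\mu$ lifts to the component of $p$, and $\mu'$ lifts to that of $p'$. By (R1), there are regular orbits from $p$ to $p'$ and back. The clearance is bounded below along them, so they are free at all times once $r_0'$ is large. The two components then coincide, and $\mu=\mu'$. Ergodic decomposition gives uniqueness among all invariant measures. Write $\mu_t$ for the equilibrium state and $\cC$ for the unique dominant component.

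\emph{Mixing.} Apply (R1) with $p'=p$ and two consecutive values of $n$, and increase $r_0$ again. Then $\cC$ has two closed paths at the vertex of $p$ which consist of edges of length one and have coprime lengths. So $\cC$ is aperiodic. First returns to this vertex give a full shift, whose return times have greatest common divisor $1$. By the Gibbs property, the number of edges before a return has an exponential tail. So does the length of each edge, uniformly given the preceding edges. Hence the return time has an exponential tail. By (R3) and \eqref{eq:holder}, $\mu_t$ mixes exponentially under $T$.

\emph{Analyticity.} Keep $r_0$ and $\cC$ fixed. Let $F_{s,y}$ be the sum of $-s\log J-y\varrho$ over edge $0$. By Proposition~\ref{prop:tail}(a), its transfer operator is analytic in $(s,y)$ in a complex neighbourhood of $(t,P(t))$. By (R2), $\cP(F_{s,y})$ is real analytic near this point, and its $y$-derivative is at most $-\tau_*$. Since $\chi_{\max}<\infty$,
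\[
h_{\mu_s}+\int\phi\,d\mu_s=(s-t)\chi(\mu_s)+(P(s)-P(t))\int\varrho\,d\mu_s\longrightarrow0\qquad(s\to t).
\]
So, for $s$ near $t$, the measure $\mu_s$ lifts, and it lifts to $\cC$, since the other components are not dominant. This gives $\cP(F_{s,P(s)})\ge0$. The opposite inequality follows as in the existence step. By the implicit function theorem, $P$ is analytic near $t$.

\emph{Derivative and strict convexity.} We have $P(s)\ge(h_{\mu_t}-s\chi(\mu_t))/\int\varrho\,d\mu_t$, with equality at $s=t$. This gives $P'(t)=-\chi(\mu_t)/\int\varrho\,d\mu_t$. A convex analytic function is strictly convex or affine. Pesin's formula \cite[Theorem~3.42]{CM} gives $P(1)\ge0$. If $P$ were affine, we would have $P(-1)\le2P(0)\le2\tau_*^{-1}\log\#\cA<A$, contrary to \eqref{eq:large}.
\end{proof}

\section{Very Unstable Periodic Orbits (Proof of Theorem~\ref{thm:main})}\label{sec:dense}

It remains to secure \eqref{eq:large}. Periodic orbits close to a tangency were studied for another purpose by Turaev and Rom-Kedar \cite{TR}.

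\begin{proposition}\label{prop:dense}
For every $A'$, the tables which have a regular periodic orbit with exponent $\chi>A'$ form an open and dense subset of $V$.
\end{proposition}

\begin{proof}
Openness follows from Lemma~\ref{lem:shadow}. Let $Q\in V$. By Corollary~\ref{cor:periodic}, it has a regular periodic orbit $x$ whose deflection $\Delta=\theta_0-\theta_{-1}$ is nonzero and as small as we wish. Apply Proposition~\ref{prop:transv} to $x$ with $n^\pm\to\infty$, along a sequence on which $g$ is constant. If $Q+\lambda g\in V$ has an orbit $x^\lambda$ with the same letters, its deflection satisfies $(\Delta^\lambda-\Delta)/\lambda\ge c_*$.

Let $\lambda$ move from $0$ towards $-2\Delta/c_*$. The orbit persists while it is regular, and its deflection cannot change sign during that time. So there is a first value $\lambda_*$ at which it ceases to be regular. If some $c_k$ tends to $0$ as $\lambda\to\lambda_*$, the exponent tends to infinity by \eqref{eq:J}, and we are done.

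Otherwise the $c_k$ stay bounded below, and the least distance $d>0$ from a flight of $x^\lambda$ to a third scatterer tends to $0$. Along a subsequence, it is attained by a fixed flight and a fixed scatterer. We show that there is a companion orbit which hits this scatterer. Insert it once per period, as collision $0$ of a periodic chain with flights $0,\dots,N-1$. Put $s=n_0\cdot v_0^\perp=\pm1$ and $z=\mathbf 1_0-\mathbf 1_{N-1}$. Then $E=sd\,z$. By Lemma~\ref{lem:shadow}, there is a periodic chain with $E=0$, and the correction is
\[
\xi+O(d^2),\qquad \xi=sd\,H^{-1}z .
\]
The operator $H$ is positive definite. The new value of $c_0$ is therefore
\[
\tfrac s2(\xi_0-\xi_{N-1})+O(d^2)=\tfrac d2\langle z,H^{-1}z\rangle+O(d^2)>0 .
\]

We must check that the new flights meet no other scatterer. Put $\eta_k=a_k(\xi_{k-1}+\xi_k)$ for $0<k<N$, and put $\eta_0=-sd$, $\eta_N=sd$. To first order, flight $k$ is displaced sideways from the old trajectory by $\eta_k$ at its start and by $-\eta_{k+1}$ at its end. The equation for $\xi$ reads $\tau_k\xi_k+\eta_k+\eta_{k+1}=0$. Eliminating $\xi$ gives
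\[
\Bigl(\frac1{a_k}+\frac1{\tau_{k-1}}+\frac1{\tau_k}\Bigr)|\eta_k|\le\frac{|\eta_{k-1}|}{\tau_{k-1}}+\frac{|\eta_{k+1}|}{\tau_k},\qquad0<k<N .
\]
Hence $|\eta_k|\le(1-c)d$ for $0<k<N$, with $c>0$ independent of $d$. At path distance at least $\tau_*$ from the inserted collisions, the displacement is thus at most $(1-c')d+O(d^2)$, with $c'>0$. Every other near miss occurs at such a point, and had distance at least $d$. So the new chain is a regular periodic orbit. Its period is fixed and $c_0=O(d)$, so its exponent tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $Q^0$ satisfying (G), we have defined a ball $V$, a finite set $\cG$ and a constant $A$. Let $U(Q^0)\subset V$ be the set given by Proposition~\ref{prop:dense} with $A'=A\tau_{\max}$, and let $U=\bigcup U(Q^0)$. This set is open, and it is dense by Lemma~\ref{lem:G}. Testing \eqref{eq:P} on the periodic orbit shows that both pressures satisfy \eqref{eq:large} on $U(Q^0)$. By Proposition~\ref{prop:dioph}, almost every table in $U(Q^0)$ is Diophantine, with $D$ the largest degree occurring in $\cG$. Lemmas~\ref{lem:two} and~\ref{lem:excess} give (a). Proposition~\ref{prop:conclusion} gives (b) and (c).
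\end{proof}

\section{Averaged Pressure and Large Deviations (Proof of Theorem~\ref{thm:ldp})}\label{sec:ldp}

Fix a Diophantine table in $U(Q^0)$, and take $\varrho=1$. Write $Z_n=Z_{[0,n]}$. By \eqref{eq:JuT} and the invariance of $\musrb$, we may study $Z_n$ in place of $J^uT^n$. Constants may depend on $t$.

\subsection{Boundary Angles as Coordinates}
Up to a constant, $\musrb$ is the measure $d\theta\,dp$ on the oriented lines carrying any given flight, where $p$ is the signed distance to the origin. Fix $\theta_{i-1}$ and vary $p$. This is a flat incoming front. By the contraction in \eqref{eq:mirror}, its stretching is comparable to that of the unstable front, so $|\partial\theta_j/\partial p|\asymp Z_{[i,j]}$. By Lemma~\ref{lem:screen}, the pair $(\theta_{i-1},\theta_j)$ is injective on each cell. Hence, on each cell of a word of length $n$,
\begin{equation}\label{eq:coords}
Z_{[i,j]}\,d\musrb\asymp d\theta_{i-1}\,d\theta_j,\qquad0\le i<j\le n .
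\end{equation}
In particular, the measure $\nu=Z_n\musrb$ gives mass at most $C$ to each cylinder $[w]$ of length $n$.

By the last claim of Lemma~\ref{lem:screen}, on each cell the pair $(\theta_{i-1},\theta_j)$ is a uniformly Lipschitz function of the deflections $\Delta_i=\theta_i-\theta_{i-1}$ and $\Delta_j=\theta_j-\theta_{j-1}$. Since $c_k=|\sin(\Delta_k/2)|$, we obtain
\begin{equation}\label{eq:integrable}
\int_{[w]}(c_ic_j)^{-s}Z_{[i,j]}\,d\musrb\le C_s\qquad\text{for }0\le s<1 .
\end{equation}

\subsection{The Upper Bound}
\begin{lemma}\label{lem:upper}
For $t>-1$, we have $\limsup\frac1n\log\int Z_n^{1-t}\,d\musrb\le P(t)$. For $t\le-1$, the integrals are infinite.
\end{lemma}

\begin{proof}
We have $Z_n\ge e^{-C_0}/c_0$, and $\int c_0^{-2}\,d\musrb=\infty$. This proves the second claim. In general, the integral equals $\int Z_n^{-t}\,d\nu$. For $t\ge0$, it is at most $C\sum_w\sup_{[w]}\exp(S_n\phi+nP(t))$, and Proposition~\ref{prop:gap} applies.

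Let $-1<t<0$. We must account for the indices with $\tilde u_i<u_i$. Let $i_-$ be the largest such index with $Y_i^-\le Y_i^+$, or $0$ if there is none. Let $i_+$ be the smallest such index with $Y_i^->Y_i^+$, or $n$ if there is none. Since $Y_i^-$ increases and $Y_i^+$ decreases, $i_-<i_+$, and no depth strictly between them is truncated. With $\tilde u=\max_i\tilde u_i$, we have
\[
i_-\le Y_{i_-}^-\le\tilde u,\qquad n-i_+\le Y_{i_+}^+\le\tilde u,\qquad \tilde u\le K(m_0+1+\Lambda_n^{m_0}).
\]
The last bound holds because a single event is a packing. Put $Z_{\rm out}=Z_n/Z_{[i_-,i_+]}$, so that $0\le\log Z_{\rm out}\le2C_0\tilde u$.

Choose $p>1$ with $|t|<1/p\le2|t|$. By \eqref{eq:J},
\[
Z_n^{|t|}\le C\,\Bigl[(c_{i_-}c_{i_+})^{-|t|}Z_{\rm out}^{-1/p}\Bigr]\,\Bigl[Z_{\rm out}^{3|t|}\,Z_{[i_-+1,i_+-1]}^{|t|}\Bigr].
\]
The sum $\Phi_n+nP(t)$ contains the terms $|t|\log J\circ\sigma^i$ for $i_-<i<i_+$. It has at most $2\tilde u+1$ other terms, each at least $-C_0|t|$. So the second bracket is at most
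\[
C\exp\bigl(nP(t)+\Phi_n+8C_0|t|\tilde u\bigr)\le C_{m_0}\exp\bigl(nP(t)+\Phi_n+\kappa\Lambda_n^{m_0}\bigr).
\]
For fixed $w,i_-,i_+$, the first bracket is bounded in $L^p([w],\nu)$, by \eqref{eq:integrable} with $s=p|t|$. Hence it is bounded in $L^1([w],\nu)$. Sum over the at most $(n+1)^2$ pairs $(i_-,i_+)$, and apply Proposition~\ref{prop:gap}.
\end{proof}

\subsection{The Lower Bound}
Write $\chi_t=\chi(\mu_t)$ and $h_t=h_{\mu_t}$.

\begin{lemma}\label{lem:lower}
For all $t\in\bR$, $\beta\ge0$ and $\eta>0$,
\[
\liminf_{n\to\infty}\frac1n\log\musrb\Bigl\{\Bigl|\frac1n\log Z_n-\chi_t-\beta\Bigr|<\eta\Bigr\}\ge-(\chi_t-h_t+2\beta).
\]
\end{lemma}

\begin{proof}
Take a periodic point $p$ in the dominant component for $t$. As in the proof of uniqueness, it stays in the dominant component when $r_0$ increases. Some trajectory starting on $W^u_{\rm loc}(p)$ has a tangency; otherwise the images of this curve would be smooth unstable curves of unbounded length. List the first tangency of this trajectory as collision $0$. We get $z\in X$, backward asymptotic to the orbit of $p$, with $c_0(z)=0$ and $\inf_{k<0}\delta(\sigma^kz)>0$. Take $r_0$ so large that this infimum exceeds $\vartheta^{r_0}$, and put $\ve=e^{-\gamma r_0}$. Let $G$ be the set of coded points whose vertex at time $0$ is that of $p$. Then $\mu_t(G)>0$. Fix a large $N$ such that $\sigma^{-N}z$ has the same letters as $p$ on $[-r_0,r_0)$.

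For $x\in G\cap\sigma^{-n}G$, form a chain with collisions $0,\dots,n+N$. It follows $x$ up to time $n$, and then follows $\sigma^{-N}z$. Change its two boundary angles by arbitrary amounts in $[-\ve,\ve]$. Then $E=O(\ve)$ next to the times $0$, $n$ and $n+N$, and $E=0$ elsewhere. Lemma~\ref{lem:shadow} corrects $\theta_k$ by
\[
O\bigl(\ve\,e^{-\gamma\dist(k,\{0,n,n+N\})}\bigr).
\]
For $k<n+N$, these corrections are small relative to the clearances, and the relative errors are summable.

If the last boundary angle is left unchanged, the last deflection is $O(\ve e^{-\gamma N})$. Its derivative with respect to that angle is $1+O(\ve)$, because $a_{n+N}=O(\ve)$. Put $d=\ve e^{-\beta n}/10$. The pairs of boundary angles for which $c_{n+N}\in[d,2d]$ therefore have area at least $\ve d$. These pairs give orbits, and $Z_{n+N}\asymp Z_{n-1}(x)/d$ on them. By \eqref{eq:coords}, these orbits have $\musrb$-measure at least $C^{-1}d^2/Z_{n-1}(x)$.

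By mixing, $\mu_t(G\cap\sigma^{-n}G)\to\mu_t(G)^2>0$. By the Shannon--McMillan--Breiman and ergodic theorems, this set contains $e^{n(h_t+o(1))}$ points $x$ with different words on $[0,n)$ and with $Z_{n-1}(x)=e^{n(\chi_t+o(1))}$. The corresponding sets of orbits are disjoint, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Lemma~\ref{lem:lower} with $\beta=0$ gives
\[
\liminf\frac1n\log\int Z_n^{1-t}\,d\musrb\ge(1-t)\chi_t-(\chi_t-h_t)=P(t).
\]
Together with Lemma~\ref{lem:upper}, this determines $\Pav$.

The limiting cumulant generating function $s\mapsto\Pav(1-s)$ is finite near $0$, and its Legendre transform is $I$. The upper bound for closed sets is therefore given by \cite[Theorem~2.3.6(a)]{DZ}. By Theorem~\ref{thm:main}(b),
\[
I(\chi_t)=\chi_t-h_t\quad(t\ge-1),\qquad I(\chi_{-1}+\beta)=\chi_{-1}-h_{-1}+2\beta\quad(\beta\ge0).
\]
These points fill $(\chi_{\min},\infty)$. The function $I$ is infinite below $\chi_{\min}$. Being convex and lower semicontinuous, it is continuous from the right at $\chi_{\min}$. So Lemma~\ref{lem:lower} gives the lower bound for open sets. Finally, $I'(\chi_t)=1-t$ for $t>-1$, which gives strict convexity on $[\chi_{\min},\chi_{-1}]$, and the second formula above equals $2(\chi_{-1}+\beta)-P(-1)$.
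\end{proof}

\begin{thebibliography}{CDLZ}
\bibitem[BCD]{BCD} V. Baladi, J. Carrand and M. F. Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, arXiv:2209.00982.
\bibitem[BD1]{BD1} V. Baladi and M. F. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. 33 (2020), 381--449.
\bibitem[BD2]{BD2} V. Baladi and M. F. Demers, \emph{Thermodynamic formalism for dispersing billiards}, J. Mod. Dyn. 18 (2022); arXiv:2009.10936.
\bibitem[vBD]{vBD} H. van Beijeren and J. R. Dorfman, \emph{A note on the Ruelle pressure for a dilute disordered Sinai billiard}, arXiv:nlin/0112031.
\bibitem[BC]{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).
\bibitem[BM]{BM} M. Bialy and A. E. Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017).
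\bibitem[Bu]{Bu} J. Buzzi, \emph{Maximal entropy measures for piecewise affine surface homeomorphisms}, Ergodic Theory Dynam. Systems 29 (2009).
\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.
\bibitem[Ca]{Ca} J. Carrand, \emph{A family of natural equilibrium measures for Sinai billiard flows}, arXiv:2208.14444.
\bibitem[CWZ]{CWZ} J. Chen, F. Wang and H.-K. Zhang, \emph{Markov partition and thermodynamic formalism for hyperbolic systems with singularities}, arXiv:1709.00527.
\bibitem[CM]{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.
\bibitem[CD]{CD} V. Climenhaga and J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.
\bibitem[CDLZ]{CDLZ} V. Climenhaga, M. F. Demers, Y. Lima and H.-K. Zhang, \emph{Lyapunov exponents and nonadapted measures for dispersing billiards}, arXiv:2308.08042.
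\bibitem[DZ]{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem[DK]{DK} M. F. Demers and A. Korepanov, \emph{Rates of mixing for the measure of maximal entropy of dispersing billiard maps}, arXiv:2204.04684.
\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[LOP]{LOP} Y. Lima, D. Obata and M. Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, arXiv:2405.04676.
\bibitem[MU]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.
\bibitem[PS]{PS} V. Petkov and L. Stoyanov, \emph{Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems}, Wiley, 2017.
\bibitem[RY]{RY} L. Rey-Bellet and L.-S. Young, \emph{Large deviations in non-uniformly hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems 28 (2008).
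\bibitem[Sa]{Sa} O. Sarig, \emph{Existence of Gibbs measures for countable Markov shifts}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem[Sh]{Sh} P. C. Shields, \emph{The Ergodic Theory of Discrete Sample Paths}, Amer. Math. Soc., 1996.
\bibitem[TR]{TR} D. Turaev and V. Rom-Kedar, \emph{Elliptic islands appearing in near-ergodic flows}, Nonlinearity 11 (1998).
\bibitem[Y1]{Y1} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998).
\bibitem[Y2]{Y2} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).
\end{thebibliography}

\end{document}
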